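\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmin}{Theorem}
\renewcommand{\thethmin}{\Alph{thmin}}
\newtheorem*{corollaryC}{Corollary C$'$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definitionsn}{Definition}
\theoremstyle{remark}
\newtheorem*{remarksn}{Remarks}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Ss}{\mathbb S}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}

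\begin{document}
\title{On the homotopy type of spaces of codimension one foliations in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a parametric $h$-principle for smooth codimension one foliations on closed manifolds of dimension at least four. Consider the foliations whose leaves are all dense and which contain, without holonomy, a fixed compact piece of leaf with a nonseparating closed hypersurface. They form a space weakly homotopy equivalent to the corresponding space of formal foliations. This piece of leaf thus plays the role of the overtwisted disk of contact topology. We also deform every taut foliation to one of this kind. As a result, two taut foliations are joined by a path of foliations if and only if they are formally homotopic.
\end{abstract}

\tableofcontents
\bigskip

Let $M$ be a closed connected oriented manifold of dimension $n$. All foliations below are $C^\infty$, of codimension one and transversely oriented. They form a subspace $\FF(M)$ of the space $\PP(M)$ of transversely oriented hyperplane fields, with the $C^\infty$ topology. We ask how much of the topology of $\FF(M)$ can be read from formal data.

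A foliation determines a \emph{formal foliation}, that is, a Haefliger structure together with a hyperplane field (cf.\ Section~\ref{ss:haef}). This gives a map
$$\FF(M)\longrightarrow \HH(M)\times\PP(M),$$
where $\HH(M)$ is the space of Haefliger structures. W.~Thurston \cite{Th} proved that every formal foliation comes from a foliation, up to a concordance of the first factor and a homotopy of the second. For $n\ge4$, G.~Meigniez \cite{Me1} showed that the foliation can be taken \emph{minimal}, meaning that all its leaves are dense. These are existence theorems. On open manifolds there is a version with parameters (see \cite{Ha} and \cite[Section 2]{Me2}), but on closed manifolds the flexibility results for families that we know of concern dimension~$3$. There, building on work of A.~Larcanch\'e \cite{La}, H.~Eynard-Bontemps \cite{Ey} proved that $\FF(M)$ and $\PP(M)$ have the same connected components, and that taut foliations which are homotopic as plane fields are joined by a path of foliations.

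The introduction of \cite{Ey} asks whether foliations satisfy a \emph{parametric} $h$-principle, on the model of Y.~Eliashberg's theorem for contact structures \cite{El}. In that theorem, and in its extension to all dimensions \cite{BEM}, flexibility comes from a fixed piece of the structure, the overtwisted disk. We show that for $n\ge4$ there is such a piece for minimal foliations, and that it is a very common one.

\begin{definitionsn}
A \emph{handle} is a compact connected $(n-1)$-manifold, with nonempty connected boundary, whose interior contains a closed connected two-sided hypersurface that does not separate it. A foliation is \emph{ductile} if it is minimal and some leaf contains a handle along which the holonomy is trivial.
\end{definitionsn}

A minimal foliation is ductile as soon as a leaf without holonomy contains a nonseparating closed two-sided hypersurface: take a regular neighbourhood of the hypersurface and of a loop crossing it once. For instance, let $\eta$ be a closed form on a closed oriented surface $S$, which vanishes on a punctured torus and has an irrational period. Then $dz+\eta$ defines a ductile foliation of $S\times\R/\Z\times N$, for any closed connected oriented manifold $N$.Fix a nonempty finite union $Y\subset M$ of disjoint cooriented handles, and the germ along $Y$ of a product foliation having $Y$ in its leaves. Let $\DD(M,Y)$ be the space of minimal foliations with this germ. Define $\HH(M,Y)$ and $\PP(M,Y)$ by prescribing the same germ. As usual, the members of a compact family must agree with the model on a common neighbourhood of $Y$.

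\begin{thmin}\label{t:main}
If $n\ge4$, the map $\DD(M,Y)\to\HH(M,Y)\times\PP(M,Y)$ is a weak homotopy equivalence.
\end{thmin}

Say that two foliations are \emph{formally homotopic} if their images in $\HH(M)\times\PP(M)$ are joined by a path. For path components there is no need to fix the handle.

\begin{thmin}\label{t:pi0}
If $n\ge4$, two ductile foliations are joined by a path of ductile foliations if and only if they are formally homotopic.
\end{thmin}

Recall that a foliation is \emph{taut} if every leaf meets a closed transversal.

\begin{thmin}\label{t:taut}
If $n\ge4$, every taut foliation is joined by a path of foliations to a ductile one.
\end{thmin}

Together, the last two theorems classify taut foliations up to deformation through foliations.

\begin{corollaryC}
If $n\ge4$, two taut foliations are joined by a path of foliations if and only if they are formally homotopic. In particular, they are so joined if they are homotopic as hyperplane fields and concordant as Haefliger structures.
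\end{corollaryC}

\begin{remarksn}\leavevmode
\begin{itemize}
\item Theorem~\ref{t:main} fails for $n=3$, since $\Ss^3$ has no minimal foliation \cite{No}. The space of taut foliations of a $3$-manifold also has components that plane fields do not detect \cite{Bo,Vo}.
\item The path in Theorem~\ref{t:taut} cannot always be made of taut foliations. On $\Ss^{n-1}\times\Ss^1$, fibrations over the circle form an open set, by Reeb stability. This set is also closed among taut foliations. Indeed, let $\GG$ be a taut limit of fibrations, and take a closed transversal of degree $d$ meeting all its leaves. It meets each leaf of the nearby fibrations $|d|$ times, hence each leaf of $\GG$ at most $|d|$ times. So the leaves of $\GG$ are compact and $\GG$ is a fibration.
\item As in Thurston's theorem, the Haefliger structure is part of the formal data. We do not compute the homotopy type of $\HH(M)$, and we do not know whether this space is connected for $n\ge4$. In some cases the condition is automatic. A transversely affine foliation is given by a form $\alpha$ with $d\alpha=\alpha\wedge\eta$ and $d\eta=0$. Its Haefliger structure $dy+\alpha+y\eta$ is deformed to $dy$ by scaling first $\alpha$ and then $\eta$. So two taut foliations of this kind, for example two fibrations, are joined by a path of foliations as soon as they are homotopic as hyperplane fields.
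\end{itemize}
\end{remarksn}

\subsection*{The method of Thurston and Meigniez}

Our local tools come from the construction of a single foliation in \cite{Th}, in the form given to it in \cite{Me1}. We recall its three steps.\medskip

\emph{Step 1}. The singularities of the Haefliger structure are traded for \emph{holes} $\Sigma\times\D^2\times I$, where $\Sigma$ is a product of two spheres. The foliation is defined outside the holes and has holonomy around $\partial\D^2$.\medskip

\emph{Step 2}. Two saddles are created in each slice $\D^2\times I$. The levels between them are punctured tori, so they can absorb a holonomy which is a commutator. This leaves singularities along two copies of $\Sigma$. They disappear if $\Sigma$ has a circle factor and if there is holonomy along this circle at the levels of the saddles. A circle factor can be created by surgery, and the new holonomy is supplied by further holes.\medskip

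\emph{Step 3}. To end this process, a tube is dug along a transverse arc from the top of the hole to its bottom. In the enlarged hole, the pieces can provide one another with the holonomy they need.

\subsection*{Outline of the proof of Theorem \ref{t:main}}

In a family, holes have to appear gradually as the parameter moves, and pieces that depend on one another cannot be put in place one at a time. In dimension $3$, the fillings of \cite{La,Ey} are started by inserting Reeb components, which we cannot afford. We replace the circular arrangement by a finite chain that ends at the handle. The point is that one can cut the leaves along a \emph{closed} hypersurface and reglue them with holonomy, without making any hole.

\paragraph{The flexible case (Sections \ref{s:box} and \ref{s:ductile}).} Consider a family of formal foliations with parameter $t$.\medskip

\emph{Step 1}. We make it a family of foliations outside some holes (Proposition~\ref{p:holes}). This uses the wrinkling theorem of Eliashberg and Mishachev \cite{EM1}, which they applied to foliations of higher codimension in \cite{EM2}. It is carried out in the appendix.\medskip

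\emph{Step 2}. Adding more holes, we make every leaf dense in the complement of the holes (Lemma~\ref{l:minimal}). Local holonomy is used in the same way in \cite{Me1}.\medskip

\emph{Step 3}. We fill the holes one by one (Proposition~\ref{p:fill}). The saddles in a hole are removed by holonomy across a first hypersurface. The saddles created along its boundary are removed by holonomy across disks. The boundaries of these disks are then stretched \emph{along the leaves} until they pass through the handle, which removes the last saddles. Two difficulties arise. First, the hypersurfaces of this chain cross one another. We keep them apart by using them in disjoint regions of the space of pairs (parameter, level). Second, the paths to the handle must be disjoint, and general position does not give this when there are many parameters. We use instead the fact that only two levels need a path for each value of the parameter (Lemma~\ref{l:connect}).

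\paragraph{Reduction to the flexible case (Section \ref{s:taut}).} In a taut foliation, we create a handle and make the leaves dense with the help of the solid torus fillings of Schweitzer and Larcanch\'e. Once the handle exists, Step~3 allows it to take over from these fillings, which can then be removed.

\section{From hypersurfaces to holonomy in a foliated box}\label{s:box}

This section describes the local operation used throughout the paper, and proves Lemma~\ref{l:block}, which removes the singularities that it creates. From now on $n\ge4$. The parameter $t$ ranges over a closed disk $K$ of dimension $k\ge0$, and is often omitted. Families are continuous in $t$ for the $C^\infty$ topology. Interiors of subsets of $K$ are taken in $K$.

\subsection{Haefliger structures in families}\label{ss:haef}

A \emph{Haefliger structure} on $M$ is the germ, along $M\times\{0\}\subset M\times\R$, of an integrable form $dy+A(y)$, where $A(y)$ is a $1$-form on $M$ depending smoothly on $y$. Its \emph{differential} is $A(0)$. Where the differential is nonzero, it defines a foliation. The members of a family are required to be defined on a common neighbourhood of $M\times\{0\}$, and the homotopy groups of $\HH(M)$ are defined by such families. A concordance, that is, a Haefliger structure on $M\times[0,1]$, restricts to a path in $\HH(M)$.

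A foliation with unit normal $\nu$ gives a Haefliger structure by pull-back under $(x,y)\mapsto\exp_x(y\nu(x))$. A formal foliation $(\gamma,\xi)$ is \emph{genuine} on an open set if the differential of $\gamma$ is a nonsingular form defining $\xi$ there.

An \emph{isomorphism} is a germ $(x,y)\mapsto(x,g_x(y))$ with $g_x(0)=0$ and $g_x'>0$. Such germs form a convex set. Two Haefliger structures that define the same foliation on an open set are related there by a unique isomorphism, obtained by matching local first integrals which agree on the zero section. It depends continuously on parameters (see \cite[Section 2]{Me2}). So a family which is genuine everywhere may be regarded as a family of foliations. Likewise, a compactly supported modification may be described in any isomorphic local model.

If $F$ is a function and $dy+A(y)$ is integrable near the graph of $F$, translating the graph to the zero section gives a Haefliger structure. We denote it by $[F,A]$. Its differential is
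$$\alpha=dF+A(F).$$

\subsection{Switching on a sheet}\label{ss:sheet}

A \emph{box} is an embedded product $B\times I$, where $B$ is a compact connected $(n-1)$-manifold and $I$ a segment, foliated by the slices $B\times\{z\}$.

A \emph{sheet} is a compact cooriented hypersurface $W\subset B$, transverse to $\partial B$. Its boundary consists of $W\cap\partial B$ and of a closed, possibly empty, manifold $V\subset\Int B$, called the \emph{rim}. We fix a thin tubular neighbourhood $V\times\D^2$ in which $W$ is the product of $V$ with a radius. We also fix a $1$-form $\beta$ on $B$, supported close to $W$, with the following properties.
\begin{itemize}
\item Outside $V\times\frac12\D^2$, it equals $\chi(e)\,de$. Here $\chi\ge0$ has integral $1$, and $e$ is a coordinate normal to $W$ which is the polar angle near $V\times\partial\D^2$.
\item On $V\times\D^2$, it is pulled back from $\D^2$.
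\end{itemize}
For any function $v$, the form $dz+v(z)\beta$ is integrable away from the rim, and its leaves are displaced by the flow of $v$ when they cross $W$. To extend it over the rim as a Haefliger structure, we need two ingredients. The first is a classical action of the affine group on the line.

\begin{definition}
A \emph{bump} is a pair $(v,w)$ of smooth compactly supported functions on $\R$ such that $v\ge0$, the set $\{v>0\}$ is an interval, and $vw'-wv'=v$.
\end{definition}

\begin{lemma}\label{l:bump}
Every bounded open interval is the set $\{v>0\}$ for some bump, supported in any given neighbourhood of its closure. If $(v,w)$ is a bump, so is $(cv,w)$ for $c>0$.
\end{lemma}

\begin{proof}
Choose $v$ positive on the interval, zero outside, and equal to $x^2e^{-1/x}$ near each end, where $x$ is the distance to that end. On the interval, let $w$ be the product of $v$ with a primitive of $1/v$. Near each end, $w$ has the form $\pm x^2+cv$, so it extends smoothly. Outside the interval the relation holds for any extension. The last claim is clear.
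\end{proof}

The second ingredient is a pair of saddles. Fix segments $J'\subset\Int J$ and $J\subset I$. Starting from the function $z$, perform the standard birth of two critical points of indices $1$ and $2$, and then stretch vertically. This gives a smooth path of functions $f_\rho:\D^2\times J\to J$, $\rho\in[0,1]$, such that:
\begin{itemize}
\item $f_\rho=z$ near the boundary, and everywhere if $\rho$ is close to $0$;
\item $f_\rho$ has at most two critical values, and all its levels are path-connected;
\item $f_1$ is a trivial fibration over $J'$, whose fibre $S$ is a torus minus an open disk.
\end{itemize}
Identify $f_1^{-1}(J')$ with $S\times J'$, in the obvious way near $\partial\D^2\times J'$. Choose a closed, non-exact $1$-form $a$ on $S$ which vanishes near $\partial S$. There is a $1$-form $b$ on $S$ with
\begin{equation}\label{e:twisted}
db+a\wedge b=0,\qquad b=\beta\ \text{ near }\partial S.
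\end{equation}
Indeed, the obstruction lies in $H^2_c(\Int S;L)$, where $L$ is the flat line bundle defined by $d+a\wedge$. By Poincar\'e duality this group is dual to $H^0(S;L^*)$, which vanishes because $a$ is not exact.

\begin{definition}\label{d:switch}
Let $(v,w)$ be a bump supported in $\Int J'$, and $\mu:K\to[0,\infty)$ a continuous function, the \emph{intensity}. Set
$$\rho=\min(\mu,1),\qquad\sigma=\min\big((\mu-1)_+,1\big),\qquad\tau=(\mu-2)_+ .$$
The set $V\times\D^2\times J$ is the \emph{block}; it has \emph{base} $V\times\D^2$ and \emph{height} $J$. Let $F=f_\rho$ on the block and $F=z$ elsewhere. When $\rho=1$, regard $a$ and $b$ as forms on $F^{-1}(J')$, extended by $0$ and $\beta$ outside the block. To \emph{switch on} $W$ is to replace the horizontal foliation by the pair
$$\gamma=\big[F,\ \sigma w(y)\,a+\tau v(y)\,b\big],\qquad \xi=\ker\big(dz+\tau v(z)\beta\big).$$
\end{definition}

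If the rim is empty there is no block, and the result is a foliation.

\begin{lemma}\label{l:switch}
This is a family of formal foliations, genuine outside the block, and homotopic to the horizontal foliation through the intensities $s\mu$, $s\in[0,1]$.
\end{lemma}

\begin{proof}
Only the integrability of $\omega=dy+\sigma wa+\tau vb$ has to be checked. It is clear if $\tau=0$. Otherwise $\sigma=1$, and modulo $\omega$,
$$d\omega\equiv\tau(vw'-wv')\,a\wedge b+\tau v\,db=\tau v\,(a\wedge b+db)=0$$
by \eqref{e:twisted}.
\end{proof}

Two compact subsets of $K\times I$ describe the operation:
\begin{itemize}
\item the \emph{active set} $E=\overline{\{\mu>1\}}\times(\supp v\cup\supp w)$;
\item the \emph{critical set} $C$ of pairs $(t,y)$ such that $y$ is a critical value of $f_{\rho(t)}$.
\end{itemize}
The set $C$ has at most two points over each $t$. It lies in $\{\mu>0\}\times\Int J$, and it is disjoint from $\{\mu\ge1\}\times J'$, which contains $E$.

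Several sheets can be switched on together under two conditions. For each $t$, the blocks with positive intensity must be disjoint. And when two sheets meet in $B$, their neighbourhoods included, their active sets must be disjoint. We then define $F$ block by block and add up the forms. Near the graph of $F$ the summands have disjoint supports, so integrability is preserved. Note that where a sheet crosses the block of another one, it contributes the term $\tau v(F)\beta$ to the differential.

\subsection{Removing the singularities of a block}

A sheet $W'$ \emph{cuts} the rim $V$ of $W$ if its own rim is disjoint from $V$, and if it meets $V$ transversally and positively along one fibre of a fibration $\theta:V\to\R/\Z$. We then choose the tubular neighbourhood of $V$ so that $W'$ and its nearby parallel copies meet it in sets $\theta^{-1}(\mathrm{pt})\times\D^2$. Their forms are $\chi_j(\theta)\,d\theta$ there, with $\chi_j\ge0$ of integral $1$.

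The next lemma is a version for families of the ``bracketed monodromy'' filling of Thurston and Meigniez \cite{Th,Me1}.

\begin{lemma}[Block Lemma]\label{l:block}
Consider a block $V\times\D^2\times J$ with intensity $\mu$ and critical set $C$. Among the other sheets whose active sets meet $\{\mu>0\}\times J$, assume that those which meet $V\times\D^2$ are parallel copies $W'_1,\dots,W'_l$ of a sheet cutting $V$. Assume also that
$$C\subset\bigcup_j\{(t,y):\tau_j(t)v_j(y)>0\}.$$
Then the family can be made genuine on the block, by a homotopy supported over $\{\mu>0\}$ in an arbitrarily small neighbourhood of the block. Around the block, the result is a foliation transverse to $\partial_z$. Every point of the block is connected in its leaf to $V\times\partial\D^2\times J$.
\end{lemma}

\begin{proof}
Choose functions $k_j(t,y)\ge0$, with compact supports in $\{\tau_jv_j>0\}\cap(\{\mu>0\}\times\Int J)$, whose sum is positive on $C$. These supports avoid the active set of the block. Let $s_j$ be a function on $\R/\Z$ with $s_j'=1-\chi_j$. Let $\kappa$ be a cutoff function on $B$, equal to $1$ on $V\times\D^2$ and supported slightly beyond. For small $\eps>0$,
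$$\varphi_x(y)=y+\eps\,\kappa(x)\sum_jk_j(t,y)\,s_j(\theta(x))$$
is a diffeomorphism of $I$ for each $x\in B$. Replace $F$ by $\varphi_x\circ F$, and $\xi$ by its pull-back under $(x,z)\mapsto(x,\varphi_x(z))$. Letting $\eps$ grow from $0$ gives a homotopy. Outside the blocks, the result is still genuine and transverse to $\partial_z$.

Let $\alpha$ be the new differential and $f=f_\rho$. Let $\partial_\theta$ be a vector field on $V$ with $d\theta(\partial_\theta)=1$. The forms $a$ and $b$ of the block vanish on $\partial_\theta$, so on the block
$$\alpha(\partial_\theta)=\eps\sum_jk_j(t,f)+\sum_j\chi_j(\theta)\Big(\tau_jv_j(\varphi_x(f))-\eps k_j(t,f)\Big).$$
Since $\tau_jv_j$ is bounded below near the support of $k_j$, the second sum is nonnegative for small $\eps$. Hence $\alpha(\partial_\theta)\ge0$, with strict inequality at the critical points of $f$. At the other points, $\alpha$ is nonzero on the slice $\{\mathrm{pt}\}\times\D^2\times J$. So $\alpha$ is nonsingular.

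Now let $\lambda$ be the form defining $\xi$, obtained by pull-back from Definition~\ref{d:switch}. It equals $\alpha$ near the boundary of the block and where $\mu=0$. The same computation, with $z$ in place of $f$, gives $\lambda(\partial_\theta)\ge0$. Choose a function $\psi\ge0$, which vanishes near the boundary of the block and where $\mu=0$, and is positive wherever $\lambda\ne\alpha$. Join successively by segments the forms
$$\lambda,\qquad\lambda+\psi\,d\theta,\qquad\alpha+\psi\,d\theta,\qquad\alpha.$$
At each point, every form on this path either is positive on $\partial_\theta$ or equals $\lambda$ or $\alpha$. This deforms $\xi$ to $\ker\alpha$.

Finally, consider a point of a slice. If its level is not in the active set, the whole level of $f$ in the slice lies in one leaf. This level is path-connected and reaches $\partial\D^2\times J$. Otherwise the point lies in $S\times J'$, where the foliation is a foliated bundle over the connected surface $S$.
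\end{proof}

\begin{remark}\label{r:cover}
The covering condition is easy to meet. Given a compact set $C\subset K\times\Int I$ and a neighbourhood of it, Lemma~\ref{l:bump} provides finitely many bumps and intensities whose active sets lie in this neighbourhood and whose sets $\{\tau_jv_j>0\}$ cover $C$.
\end{remark}

\section{Flexibility of ductile foliations}\label{s:ductile}

Here we prove Theorems~\ref{t:main} and \ref{t:pi0}. The first follows from Proposition~\ref{p:holes}, Lemma~\ref{l:minimal} and Proposition~\ref{p:fill}, which are the three steps of the outline. All families and homotopies agree with the model near $Y$.

\subsection{Families with holes}

Let $\Sigma=X\times\Ss^q$ be of dimension $n-3$, where $q\ge1$ and $X$ is a point or a sphere $\Ss^p$ with $p\ge1$. Let $B=\Sigma\times[-1,1]^2$, with coordinates $(r,e)$ on the square.

Inside $\Ss^q\times[-1,1]\times\{0\}$, attach a thin $1$-handle to $\Ss^q\times[-1,0]$ along $\Ss^q\times\{0\}$. The product of the result with $X$ is a sheet $W_0\subset B$. Its rim is
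$$V_0\simeq X\times\Ss^{q-1}\times\Ss^1,$$
and the product of $X$ with the belt sphere of the $1$-handle is a fibre of the projection to $\Ss^1$. We take the $1$-handle straight near its midpoint. More precisely, there is a chart $(\zeta,s)\in\R^{q+1}\times\R$ of $\Ss^q\times[-1,1]^2$ in which $W_0$ and its neighbourhoods lie in $X\times\{|\zeta|<1/2\}$ and are invariant under translations in $s$.

\begin{definition}\label{d:hole}
A \emph{hole} of a family of formal foliations consists of a compact set $\Lambda\subset K$ and of a family, for $t\in\Lambda$, of embeddings in $M\setminus Y$ of a neighbourhood of $B\times I$. In these coordinates, the formal foliation is the horizontal one with $W_0$ switched on. The intensity is supported in $\Int\Lambda$, and the height of the block lies in $\Int I$.

The family is \emph{holed} if it is genuine outside finitely many holes, which are disjoint for each $t$. We denote by $O_t\subset M$ the complement of the sets $B\times I$ for which $t\in\Lambda$. A holed family is \emph{minimal} if the foliation of $O_t$ is minimal for every $t$.
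\end{definition}

\begin{proposition}\label{p:holes}
A family of formal foliations which is genuine over a neighbourhood of $\partial K$ is homotopic to a holed family. The homotopy is stationary, and there are no holes, over a smaller neighbourhood of $\partial K$.
\end{proposition}

\begin{lemma}\label{l:minimal}
Suppose that, over a neighbourhood of $\partial K$, a holed family has no holes and consists of minimal foliations. Then it is homotopic to a minimal holed family, with no change and no holes over a smaller neighbourhood of $\partial K$.
\end{lemma}

\begin{proposition}\label{p:fill}
Consider a hole of a minimal holed family, with parameter set $\Lambda$. There is a homotopy, supported over $\Int\Lambda$ and away from the other holes, to a minimal holed family whose only holes are these other ones.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take a family in $\HH(M,Y)\times\PP(M,Y)$, parametrized by $K$, which comes from $\DD(M,Y)$ over $\partial K$. We must deform it into $\DD(M,Y)$, relative to $\partial K$. After reparametrizing $K$, it comes from $\DD(M,Y)$ over a collar of $\partial K$. Apply Proposition~\ref{p:holes}, then Lemma~\ref{l:minimal}, and then Proposition~\ref{p:fill} to each hole in turn.
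\end{proof}

Proposition~\ref{p:holes} is proved in the appendix. For the other two statements we use three elementary facts.

\begin{remark}\label{r:min}\leavevmode
\begin{enumerate}
\item[(i)] Removing a box with connected lateral frontier disconnects no leaf, since a path crossing the box can be diverted along this frontier. So it preserves minimality.
\item[(ii)] If a foliation is minimal on an open set that meets every leaf, it is minimal.
\item[(iii)] On a connected manifold, a foliation is minimal if every leaf lies in the interior of its closure, because these closures are then open.
\end{enumerate}
\end{remark}

\subsection{Making the leaves dense}

\begin{proof}[Proof of Lemma \ref{l:minimal}]
We start with a local move. Take a box $\D^{n-1}\times I$, a bump $(v,w)$, and two disjoint $(n-2)$-disks in $\Int\D^{n-1}$. Identify a neighbourhood of the boundary of each disk with the model $B$, where $X$ is a point, and let the disk end there as $W_0$ does. Switch on the two resulting sheets with the same intensity, and with the bumps $(v,w)$ and $(\sqrt2\,v,w)$. This creates two holes. In their complement, every leaf of the box reaches the lateral boundary. If $\tau>0$, the holonomy contains the flow of $v$ at the rationally independent times $\tau$ and $\sqrt2\,\tau$. So a leaf that meets the slab $\{v>0\}$ is dense in it.

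Let $K'\subset K\setminus\partial K$ be a compact set outside which there are no holes and the foliations are minimal. Fix $t_0\in K'$. Near a hole, every leaf can be followed outwards in the direction of the square. This remains true for $t$ near $t_0$, including when the hole is no longer present, since its intensity is then zero at $t_0$. So there is a compact subset of $O_{t_0}$ that meets every leaf of $O_t$ for all $t$ near $t_0$. By compactness, there are finitely many transverse arcs in $O_{t_0}\setminus Y$ whose interiors meet every leaf of $O_t$ for these $t$. This property is stable under small perturbations of the arcs.

Cover $K'$ by finitely many compact sets over each of which one such collection works. The arcs are fixed in $M$, so a small perturbation makes all of them disjoint. Thicken them to disjoint families of boxes, defined over slightly larger compact subsets of $K\setminus\partial K$. In each box, perform the move above, with $v>0$ along the arc and $\tau>0$ over the corresponding member of the cover.

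By Remark~\ref{r:min}(i), each new leaf contains the trace of an old leaf outside the boxes. If $t\notin K'$, the new foliation is minimal by (ii). If $t\in K'$, each new leaf meets a slab in which it is dense. The complement of the holes is connected, so (iii) applies.
\end{proof}

\subsection{Connecting a hole to the handle}

\begin{lemma}[Connection Lemma]\label{l:connect}
Consider a hole $B\times I$ of a minimal holed family, with parameter set $\Lambda$. Put $m=2^{k+1}$, and choose distinct points $o_1,\dots,o_m$ inside the face $\{r=1\}$ of $B$. Let $C\subset\Int\Lambda\times\Int I$ be a compact set with at most two points over each $t$, and $U$ a neighbourhood of $C$.

Then $C$ is covered by the interiors of finitely many compact sets $\Lambda_j\times J_j\subset U$, where $J_j$ is a segment, each with a colour $c(j)\in\{1,\dots,m\}$, such that:
\begin{enumerate}
\item if $j\ne j'$ have the same colour, then $\Lambda_j\cap\Lambda_{j'}=\varnothing$;
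\item over $\Lambda_j$, the family of embeddings of $B\times J_j$ extends to $B_j\times J_j$, where $B_j$ is the boundary connected sum of $B$ with a handle, made at $o_{c(j)}$; the added part lies in $O_t\setminus Y$ and is foliated horizontally;
\item for each $t$, the added parts are pairwise disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\eps>0$ so small that $Y\times[-\eps,\eps]$ is a union of boxes for all $t$, disjoint from the holes. Choose a component $Y_0$ of $Y$, a point $y_0\in\partial Y_0$, and disjoint segments $I_1,\dots,I_m\subset(0,\eps)$.

A \emph{fence} of colour $c$ is a continuous family of embedded arcs $g(t,z)$, indexed by a compact set $P\subset\Lambda\times I$, with the following properties. The arc $g(t,z)$ lies in a leaf for the parameter $t$. It goes from $(o_c,z)$ to a point of $\{y_0\}\times\Int I_c$, transversally to the two boundaries, and it is otherwise disjoint from the holes and from $Y\times[-\eps,\eps]$.

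By Remark~\ref{r:min}(i), the foliation of $O_t\setminus(Y\times[-\eps,\eps])$ is minimal. So such an arc exists for each $(t_0,z_0)\in C$. Lifting it to the nearby leaves, for nearby parameters, gives a fence on a neighbourhood $P$ of $(t_0,z_0)$. If $P$ is small, the arcs of a fence sweep out an embedded strip for each $t$.

By induction on $c$, we choose finitely many fences of colour $c$, the interiors of whose domains cover $C$, so that fences $g$ and $g'$ of different colours satisfy
\begin{equation}\label{e:fence}
g(t,z)\cap g'(t,z')=\varnothing\qquad\text{whenever }(t,z)\in P\cap C\text{ and }(t,z')\in P'\cap C.
\end{equation}
Suppose that the colours before $c$ have been treated, and fix $(t_0,z_0)\in C$. Since $C$ is finite over $t_0$, only finitely many arcs $g'(t_0,z')$ have to be avoided. The leaves have dimension at least $3$, so $g(t_0,z_0)$ can be chosen disjoint from them. The arcs $g'$ over the sets $P'\cap C$ form a compact subset of $K\times M$, so \eqref{e:fence} holds if $P$ is small enough. We then extract a finite cover of $C$, which completes the induction. By compactness, \eqref{e:fence} still holds with $C$ replaced by a neighbourhood $U'\subset U$.

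Now cover $K$ by the slightly enlarged cubes of a fine grid. Sorting them by the parities of their coordinates gives $2^k$ families of pairwise disjoint sets. Over each cube, $C$ is contained in the interiors of at most two segments, whose lengths tend to $0$ with the mesh. This gives sets $\Lambda_j\times J_j$, and $2\cdot2^k$ colours satisfying (1); we keep only the sets that meet $C$. If the mesh is small, each of them lies in $U'$ and in the domain of some fence of its own colour. We select one such fence for each $j$.

For each $t$, the selected strips have different colours. So they are disjoint by \eqref{e:fence}, and they end on disjoint boxes $Y_0\times I_c$. Thicken them to thin tubes inside the leaves, which can be done continuously over the convex sets $\Lambda_j$. Then add to each arc the copy of $Y_0$ on which it ends.
\end{proof}

\subsection{Filling a hole}

\begin{proof}[Proof of Proposition \ref{p:fill}]
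We switch on further sheets until every block satisfies the hypothesis of the Block Lemma. Let $C_0$ and $E_0$ be the critical and active sets of $W_0$.\medskip

\noindent\textbf{Reduction to a rim cut by a disk.} We first reach the following situation.
\begin{itemize}
\item[($*$)] There are finitely many blocks with disjoint bases and a common critical set $C$, and an $(n-2)$-disk $\Delta\subset\Int B$ which cuts all their rims. There is a neighbourhood $U$ of $C$ which avoids all active sets. Every other block satisfies the hypothesis of the Block Lemma, and its set $\{\mu>0\}\times J$ avoids $U$.
\end{itemize}
In the chart $(\zeta,s)$, the sheet $X\times\{s=0,\ |\zeta|\le1\}$ cuts $V_0$. If $X$ is a point, this sheet is a disk, and ($*$) holds with $C=C_0$.

Suppose that $X=\Ss^p$, and let $x=(x_1,x')$ be a chart of $\Ss^p$. Put $R=|\zeta|$. Inside $\Ss^p\times[0,\infty)$, attach a thin $1$-handle to $\Ss^p\times\{R\le1\}$. We take it to meet $\{x_1=0\}$ only in its middle, where it is a straight cylinder along the line $\{x'=0,\ R=2\}$. The preimage of the result in $\Ss^p\times\{s=0\}$ is a sheet $W_1$. It still cuts $V_0$, and its rim
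$$V_1\simeq\Ss^q\times\Ss^{p-1}\times\Ss^1$$
is disjoint from $W_0$. Let $\Delta$ be a regular neighbourhood, in the hypersurface $\{x_1=0\}$, of the hemisphere
$$\{x=0,\ \ |\zeta|^2+s^2=4,\ \ s\ge0\}.$$
This is a disk of dimension $p+q+1=n-2$. We take it thicker than the $1$-handle, but disjoint from $\{R=1,\ s=0\}$. It then meets $V_1$ exactly along the product of $\Ss^q$ with the belt sphere. So $\Delta$ cuts $V_1$, and also the rims of the nearby parallel copies of $W_1$.

The disk $\Delta$ and its boundary run into the base of the block of $W_0$. We therefore arrange to use $\Delta$ only far from this block in $K\times I$. Choose a compact set $\Lambda^*\subset\Int\Lambda$ and a segment $I^*\subset\Int I$ whose interiors contain, respectively, the support of the intensity of $W_0$ and the height of its block. By Remark~\ref{r:cover}, there are bumps and intensities whose active sets lie in $\Int(\Lambda^*\times I^*)\setminus E_0$ and which cover $C_0$. Assign a parallel copy of $W_1$ to each of them.

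Give all these copies the same height $J\subset\Int I$ and the same functions $f_\rho$, with $J'=I^*$. Modify their intensities, keeping the values above $1$, so that $\rho=\min(\mu,1)$ is a common function, equal to $1$ on $\Lambda^*$ and supported in $\Int\Lambda$. Switch them on. The block of $W_0$ now satisfies the hypothesis of the Block Lemma. The new blocks have a common critical set $C$, which is disjoint from $\Lambda^*\times I^*$. So ($*$) holds, with $U$ disjoint from $\Lambda^*\times I^*$.\medskip

\noindent\textbf{Passing through the handle.} Apply Lemma~\ref{l:connect} to $C$ and $U$. Take parallel copies $\Delta_1,\dots,\Delta_m$ of $\Delta$, one for each colour. Let $Z_j$ be the nonseparating closed hypersurface of the handle added in $B_j$.

Attach to $\Delta_{c(j)}$ a thin $1$-handle along an arc which leaves $B$ near $o_{c(j)}$, crosses $Z_j$ once and comes back. Frame it so that the result $\Delta_j^+\simeq\D^{n-3}\times\Ss^1$ is cooriented. In $B$, the complement of the disks and of the bases of the blocks of ($*$) is connected, and has dimension at least $3$. So the arcs can be taken in this complement, and disjoint for different colours. The sheet $\Delta_j^+\subset B_j$ still cuts the rims of ($*$). Its own rim is $\Ss^{n-4}\times\Ss^1$, and it is cut by $Z_j$.

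Switch on each $\Delta_j^+$, with a block of height $J_j$ and an intensity supported in $\Int\Lambda_j$, so that the sets $\{\tau_jv_j>0\}$ cover $C$. This is allowed: the sheets $\Delta_j^+$ present for a given $t$ are disjoint, and the earlier sheets are inactive over $U$. The blocks of ($*$) now satisfy the hypothesis of the Block Lemma.

Finally, for each $j$, switch on parallel copies of $Z_j$ which cover the critical set of $\Delta_j^+$. We take their active sets inside $\Int(\Lambda_j\times J_j)$ and disjoint from that of $\Delta_j^+$. These sheets have no rim, so they create no block.

All blocks now satisfy the hypothesis of the Block Lemma. Applying it to each of them makes the family genuine on the union $G_t$ of the hole and of the added boxes. Nothing has changed outside $G_t$.\medskip

\noindent\textbf{Minimality.} Fix $t\in\Lambda$. Each added box has a connected lateral frontier in $O_t$, so the foliation of $O_t\setminus G_t$ is minimal by Remark~\ref{r:min}(i). By (ii), it is enough to show that every leaf of $G_t$ reaches its lateral boundary.

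Let $I_t$ be the union of the segments $J_j$ with $t\in\Lambda_j$. No sheet is active at the endpoints of $I_t$. So the part of $G_t$ where $F\in I_t$ is saturated, and so is its complement. In the first part, the only blocks are those of ($*$) and those of the $\Delta_j^+$. In the second, they are those of $W_0$ and of the copies of $W_1$. In either part, the bases of the blocks are disjoint tubular neighbourhoods of submanifolds of codimension two.

A point lying over one of these bases is connected in its leaf to a point over the boundary of that base. This follows from the Block Lemma if the point is in the block, and is obvious if it is above or below. Over the complement of the bases, the foliation is transverse to $\partial_z$ and horizontal near the top and the bottom, so paths lift to the leaves. This complement is connected, so the leaf reaches the lateral boundary.
\end{proof}

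\begin{remark}\label{r:open}
The proofs of Lemma~\ref{l:connect} and Proposition~\ref{p:fill} do not use the compactness of $M$. They apply on any connected open subset of $M$ that contains $Y$ and the holes, and they produce compactly supported homotopies.
\end{remark}

\subsection{Changing the handle}

\begin{proof}[Proof of Theorem \ref{t:pi0}]
The condition is clearly necessary. Let $\GG_0$ and $\GG_1$ be formally homotopic ductile foliations, with handles $Y_0$ and $Y_1$. Since the holonomy of $Y_i$ is trivial, $\GG_i$ is a product near $Y_i$. After an isotopy of $\GG_1$, the two foliations agree near a point $o\notin Y_0\cup Y_1$.

Let $(\gamma_t,\xi_t)$ be a formal path from $\GG_0$ to $\GG_1$. We make it constant near $o$. For $\xi_t$ this is possible because $\Ss^{n-1}$ is simply connected. Near $o$, the structure $\gamma_t$ is isomorphic to $[u_t,0]$, where $u_t$ depends continuously on $t$ and $u_0=u_1$. It suffices to replace $u_t$ by $u_t+\eta(u_0-u_t)$, for a cutoff function $\eta$ equal to $1$ near $o$.

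Choose a handle $Y$ in a small box around $o$ on which the path is now constant, for instance a punctured $\Ss^1\times\Ss^{n-2}$. Change the function $u_0$ inside the box so that it becomes a submersion near $Y$, constant on $Y$. The Gauss map $Y\to\Ss^{n-1}$ is null-homotopic, since $Y$ retracts to a complex of dimension at most $n-2$. So the hyperplane field can be deformed, inside the box, to be tangent to the new levels near $Y$. Performing these changes for all $t$ gives a formal path $(\gamma'_t,\xi'_t)$ which is a fixed product foliation near $Y$. For $i=0,1$, its endpoint $(\gamma'_i,\xi'_i)$ is homotopic to $\GG_i$ relative to a neighbourhood of $Y_i$.

By Theorem~\ref{t:main} for $Y_i\cup Y$, this endpoint is homotopic, relative to a neighbourhood of $Y_i\cup Y$, to a minimal foliation $\GG'_i$. By Theorem~\ref{t:main} for $Y_i$, there is a path from $\GG_i$ to $\GG'_i$ in $\DD(M,Y_i)$. By Theorem~\ref{t:main} for $Y$, there is a path from $\GG'_0$ to $\GG'_1$ in $\DD(M,Y)$.
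\end{proof}

\section{Ductilization of taut foliations}\label{s:taut}

We now prove Theorem~\ref{t:taut}. The additional ingredient is the following result; see \cite[Section 1]{Ey} for an account of it in this form.

\begin{theorem}[Schweitzer \cite{Sc}, Larcanch\'e \cite{La}]\label{t:torus}
There is a continuous map which extends each foliation of $\partial\D^2\times\Ss^1$ transverse to the last factor to a foliation of $\D^2\times\Ss^1$ transverse to the boundary. The extension of the foliation by meridians can be deformed to the foliation by disks, through foliations and relative to the boundary.
\end{theorem}

Pulling back by a self-map of $\D^2$ that retracts a collar radially onto the boundary, we may assume that all these foliations are radially invariant near the boundary.

\begin{proof}[Proof of Theorem \ref{t:taut}]
A taut foliation $\GG$ of $M$ has an embedded closed transversal that meets every leaf. We work in a neighbourhood $\D^{n-1}\times\Ss^1$ of it, foliated by disks, and we take $K=[0,3]$.

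An $(n-2)$-disk $\Delta\subset\Int\D^{n-1}$ can be switched on in two ways. It can end in a \emph{hole}, as in the proof of Lemma~\ref{l:minimal}. It can also end in a \emph{tube}. By this we mean that we use the form $dz+\tau v(z)\beta$ outside $\partial\Delta\times\D^2\times\Ss^1$, and leave this set unfoliated for the moment.\medskip

\noindent\textbf{Creating a handle.} Choose such a disk $\Delta$, a small circle crossing it once, and a thin sheet $W\simeq\D^{n-3}\times\Ss^1$ along this circle. Then $\Delta$ cuts the rim $V$ of $W$. Switch on $W$ with intensity $\min(t,1)$. Its active set is empty, and its critical set $C$ avoids $[1,3]\times J'$. For $t\ge1$, its block contains $V\times S\times J'$, foliated horizontally. Let $V'$ be a component of $V$, and let $z_0\in\Int J'$. Then $Y=V'\times S\times\{z_0\}$ is a handle.

We switch on two systems of pairwise disjoint disks. Each system contains:
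\begin{itemize}
\item parallel copies of $\Delta$, whose active sets avoid $[1,3]\times J'$;
\item pairs of small disks close to $\partial\D^{n-1}$, with bumps $(v,w)$ and $(\sqrt2\,v,w)$, such that the intervals $\{v>0\}$ cover $\Ss^1$.
\end{itemize}
The disks of the first system end in tubes, and their intensities vanish near $t=0$ and $t=3$. Its copies of $\Delta$ cover $C$ over $[0,2]$, and its pairs have $\tau>0$ over $[1,2]$. The disks of the second system end in holes, whose parameter sets lie in $(1,3]$. Its copies of $\Delta$ cover $C$ over $[2,3]$, and its pairs have $\tau>0$ over $[2,3]$.

Apply the Block Lemma to the block of $W$. We get a family on the complement $M'$ of the tubes, which is genuine outside the holes and equals $\GG$ for $t=0$. For $t\ge1$, it is a fixed product foliation near $Y$.\medskip

\noindent\textbf{Removing the holes and the tubes.} Let $t\in[1,3]$. As in the proof of Proposition~\ref{p:fill}, every leaf of the complement of the holes and tubes reaches $\partial\D^{n-1}\times\Ss^1$. From there it enters the slab of a pair with $\tau>0$, in which it is dense. By Remark~\ref{r:min}(iii), the holed family on $M'$ is minimal over $[1,3]$. Proposition~\ref{p:fill} and Remark~\ref{r:open} remove all its holes, without changing it near $t=1$ or near the tubes.

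Extend the resulting foliations of $M'$ over each tube, by the product of $\partial\Delta$ with the foliations of Theorem~\ref{t:torus}. This gives a path of foliations of $M$. For $t=0$ and $t=3$, the boundaries of the tubes are foliated horizontally. So the second part of Theorem~\ref{t:torus} lets us prolong the path at both ends, until the tubes are foliated horizontally as well. The prolonged path starts at $\GG$. Its endpoint contains the handle $Y$ without holonomy, and is minimal by Remark~\ref{r:min}(ii).
\end{proof}

\begin{proof}[Proof of Corollary C$\,'$]
A path of foliations is a formal homotopy. Conversely, deform two formally homotopic taut foliations to ductile ones by Theorem~\ref{t:taut}. These are still formally homotopic, and Theorem~\ref{t:pi0} applies.
\end{proof}

\section{Appendix: From formal foliations to families with holes}\label{s:app}

We prove Proposition~\ref{p:holes}. The singularities are first put in a standard form, and this form is then replaced by holes.

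\subsection{Reduction to wrinkles}

On $\R^k\times\R\times\R^{n-1}$, with coordinates $(t,z,x)$ and a splitting $x=(x_-,x_+)$, consider the family of functions
$$u=h(t,z)+Q(x),\qquad h=z^3+3(|t|^2-1)z,\qquad Q=|x_+|^2-|x_-|^2 .$$
A \emph{wrinkle} is a family of functions equivalent to the restriction of $u$ to a neighbourhood of the disk $D=\{|t|^2+z^2\le1,\ x=0\}$. The equivalence consists of changes of coordinates, in the source and the target, which are fibred over the parameter space. A \emph{regularized differential} of $u$ is a form $dQ+g\,dz$, where $g>0$ on $\{x=0\}$ and $g=\partial_zh$ outside a small neighbourhood of $D$. A family of functions is \emph{wrinkled} if it consists of submersions outside finitely many disjoint wrinkles.

We use the fibred wrinkling theorem, in the case of real-valued functions.

\begin{theorem}[Eliashberg--Mishachev {\cite[Theorem 1.5B]{EM1}}]\label{t:EM}
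Let $u$ be a smooth function on an open set $\Omega\subset\R^k\times M$. Let $\lambda$ be a nonsingular $1$-form along the fibres $\{t\}\times M$, equal to the fibrewise differential of $u$ near a closed set $A\subset\Omega$. Then, near any compact subset of $\Omega$, the function $u$ has arbitrarily $C^0$-close wrinkled approximations, with arbitrarily small wrinkles. They equal $u$ near $A$, and their regularized differentials are homotopic to $\lambda$, through nonsingular forms and relative to a neighbourhood of $A$.
\end{theorem}

A \emph{wrinkle} of a family of formal foliations is a fibred chart in which $\gamma$ is isomorphic to $[u,0]$, for the model function $u$, and $\xi$ is defined by a regularized differential.

\begin{lemma}\label{l:wrinkle}
Let $A\subset K\times M$ be a closed set which contains a neighbourhood of $\partial K\times M$, and near which a family of formal foliations is genuine. Then the family is homotopic, relative to $A$, to one which is genuine outside finitely many disjoint wrinkles contained in the complement of $A$.
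\end{lemma}

\begin{proof}
Represent the Haefliger structures by foliations of $M\times(-\eps,\eps)$. We deform them by moving the zero section slightly. For small $\eps$, we can cover $K\times M$ by compact sets $N_1,\dots,N_l$, each having a neighbourhood $\Omega_i$ over which these foliations have a family of first integrals. Over $\Omega_i$, the first integrals identify sections with functions.

Suppose that the family is genuine near $A\cup N_1\cup\dots\cup N_{i-1}$, apart from finitely many wrinkles. Enlarge this closed set by compact neighbourhoods of the wrinkles, and call the result $A'$. Remove smaller closed neighbourhoods of the wrinkles from $\Omega_i$, so that the family is genuine near $A'\cap\Omega_i$.

On $\Omega_i$, the current section is a family of functions, continuous in $t$. Approximate it, in the fibrewise $C^1$ topology, by a function which is smooth in all variables, and smooth out $\xi$ accordingly. Apply Theorem~\ref{t:EM} near $N_i\setminus\Int A'$, relative to a closed neighbourhood of $A'$. Inside this neighbourhood the change is $C^1$-small, so it can be cut off near $A'$ without creating singularities. Cut off also the change of section, and the homotopy of $\xi$, outside a neighbourhood of $N_i$. If the wrinkles are small enough, those that meet $N_i$ are not affected by this cutoff. We keep them, and disregard the others. This completes step $i$.
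\end{proof}

\subsection{From wrinkles to holes}

\begin{proof}[Proof of Proposition \ref{p:holes}]
Apply Lemma~\ref{l:wrinkle}, with $A$ containing neighbourhoods of $\partial K\times M$ and $K\times Y$. It remains to treat one wrinkle, by a compactly supported homotopy in its chart.

Put $r=|x_-|\,|x_+|$. Choose $\delta>0$ and a compact neighbourhood $N$ of the disk $\{|t|^2+z^2\le1\}$ so that the chart contains $N\times\{r\le3\delta,\ |Q|\le3\delta\}$. Let $\kappa(t,z)$ be a cutoff function, supported in $\Int N$ and equal to $1$ near the disk. Let $\eta(x)$ be a cutoff function, supported in $\{r<\delta,\ |Q|<\delta\}$ and equal to $1$ near $0$. Since $\partial_zh\ge-3$, with positive values outside the disk, we have $\partial_zh+4\kappa>0$.\medskip

\noindent\textbf{Concentrating the descent.} Let $\ell>0$ be small, and put $z_j=j\ell$ for $j\in\Z$. Let $\chi_j(z)\,dz$ be the pull-back of the form $\chi(e)\,de$ of the sheet $W_0$ under $e=3(z-z_j)/\ell$. Let $s(z)$ be an $\ell$-periodic function with
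$$s'=4-4\ell\sum_j\chi_j,\qquad|s|\le4\ell.$$
Deform $u$ linearly to $u'=u+\eta\kappa s$. If $\ell$ is small, then
\begin{equation}\label{e:saw}
du'(\nabla Q)>0\ \text{ for }x\ne0,\qquad\partial_zu'+4\ell\kappa\sum_j\chi_j>0\ \text{ for }x=0 .
\end{equation}

\noindent\textbf{Compensating by holonomy.} Choose a bump $(v,w)$ supported in $(-\delta/2,\delta/2)$, with $v\ge1$ near $0$. For the finitely many $j$ such that $\kappa\chi_j\not\equiv0$, choose a compact set $\Lambda_j$ with $\Lambda_j\times[z_j-\ell/2,z_j+\ell/2]\subset N$. Choose also an intensity $\mu_j$, supported in $\Int\Lambda_j$, such that $\tau_j(t)\ge1$ whenever $\kappa(t,\cdot)\chi_j\not\equiv0$. Both choices are possible for small $\ell$. On $\{r\le\delta\}$, replace $[u',0]$ by
$$\Big[\,u',\ \sum_j\tau_j\,v\big(y-h(t,z_j)\big)\,\chi_j(z)\,dz\,\Big].$$
The added form involves only $y$ and $z$, so it is integrable. Along the graph of $u'$ it is supported in $\{|Q|\le\delta\}$. On $\{x=0\}\cap\supp\chi_j$ we have $u'-h(t,z_j)=O(\ell)$, so the factor $v$ is at least $1$ there. By \eqref{e:saw}, the new differential is positive on $\partial_z$ for $x=0$, and on $\nabla Q$ for $x\ne0$.

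If $Q$ is definite, the set $\{|Q|\le\delta\}$ is compact and contained in $\{r=0\}$, and the modification is complete. Otherwise, $\{r>0\}$ has the coordinates $x_-/|x_-|$, $x_+/|x_+|$, $r$, $z$ and $u$. In these coordinates the set
$$\big\{\delta\le r\le2\delta,\quad|z-z_j|\le\ell/3,\quad|u-h(t,z_j)|\le\delta\big\}$$
is the product of two spheres, a rectangle and a segment. The two spheres have total dimension $n-3\ge1$. So each component of this set is a box $B\times I$ as in Definition~\ref{d:hole}, with vertical coordinate $u-h(t,z_j)$. The $j$-th added form enters it through the face $\{r=\delta\}$, exactly as the form of $W_0$ does. We continue it inside by switching on $W_0$ with intensity $\mu_j$, and we make no change beyond. This gives disjoint holes. Scaling all the intensities gives a homotopy of Haefliger structures from $[u',0]$ to the new one.\medskip

\noindent\textbf{The hyperplane field.} Let $\lambda$ be the new differential outside the holes, and the form of Definition~\ref{d:switch} inside them. The field $\nabla Q$ preserves $x_\pm/|x_\pm|$, $r$ and $z$, so it is vertical in the holes. Hence $\lambda$ is positive on $\nabla Q$ for $x\ne0$, and on $\partial_z$ for $x=0$. The regularized differential $dQ+g\,dz$ has the same two properties, and equals $\lambda$ outside a compact subset of the chart. The segment joining them is the required homotopy of hyperplane fields.
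\end{proof}

\end{document}
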